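\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,longtable}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\fy}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\I}{\infty}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

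\begin{document}

\title[Non-uniqueness in the final state problem]{Non-uniqueness in the final state problem\\ for the mass-subcritical nonlinear\\ Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlinear Schr\"odinger equation on $\R^d$, $d\ge2$, with a short range, mass-subcritical power of either sign. Solutions asymptotic to a prescribed free wave of finite energy have been obtained by compactness, which leaves their uniqueness open. We prove that uniqueness fails for every such power: for a dense set of final states, uncountably many solutions converge in $H^1$ to the same free wave.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
The first question of scattering theory is whether a free wave determines a nonlinear solution. For the nonlinear Schr\"odinger equation (NLS)
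\begin{equation}\label{NLS}
 i\p_tu+\De u=\mu F(u),\quad F(u):=|u|^\al u,\quad \mu=\pm1,\quad u:\R^{1+d}\to\C,
\end{equation}
this is the {\it final state problem}: given $u_+$, find $u$ such that
\begin{equation}\label{FS}
 u(t)-e^{it\De}u_+\to0\quad(t\to\I)
\end{equation}
in $L^2$ or in $H^1$. If there is exactly one solution, then $u_+\mapsto u(0)$ is the wave operator.

For $\al\le2/d$ the nonlinearity is of long range, and \eqref{FS} has to be modified. See Barab \cite{Ba}, and Shen and Wu \cite{SW} for recent results with large data. For $4/d\le\al<4/(d-2)$, the Strichartz estimates give a unique solution for every $u_+\in H^1$, see \cite{Ca}. Between these ranges the nonlinearity is of short range, but $L^2$ and $H^1$ are supercritical for the scaling as $t\to\I$. The classical theory there, due to Tsutsumi and Yajima \cite{TY}, Tsutsumi \cite{T1}, Cazenave and Weissler \cite{CW1}, Ginibre, Ozawa and Velo \cite{GOV}, and Nakanishi and Ozawa \cite{NO}, is set in weighted spaces.

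Nakanishi \cite{N1} removed the weight from the existence part. For $d\ge3$ and $2/d<\al<4/d$, he solved \eqref{FS} for every $u_+$ in $L^2$ or $H^1$. Holmer and Tzirakis \cite{HT} treated the defocusing equation for $d=2$ in $H^1$. These proofs are by compactness and do not give uniqueness. Murphy \cite{Mu}, and then Nakanishi and Yamamoto \cite{NY} for a larger range of powers, proved that a randomized final state almost surely has a unique solution in a suitable Strichartz class. In the negative direction, Lee \cite{Le} showed that the wave operator of the defocusing equation has no $C^{1+\beta}$ extension to $L^2$, for some $0<\beta<\al$. To our knowledge, it has remained open whether \eqref{FS} can have two solutions, and whether that wave operator extends continuously.

\subsection{Setting and the main result}
Throughout the paper we assume
\begin{equation}\label{range}
 d\ge2,\qquad 2/d<\al<4/d,\qquad \mu\in\{1,-1\}.
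\end{equation}
All solutions of \eqref{NLS} in $H^1$ are then global. We will use the exponents
\begin{equation}\label{exponents}
 \de:=\frac1\al-\frac d4\in\Big(0,\frac d4\Big),\quad
 \ga:=\frac d2-2\de\in\Big(0,\frac d2\Big),\quad
 \ka:=\frac{d\al}2-1=\frac{\al\ga}2\in(0,1).
\end{equation}

\begin{thm}\label{main}
Assume \eqref{range}. There is a set $\cA$, which is a dense subset of $H^s(\R^d)$ for every $s\ge0$, such that for each $u_+\in\cA$ there are uncountably many solutions $u\in C(\R;H^1)$ of \eqref{NLS} satisfying
\begin{equation}\label{scat}
 \lim_{t\to\I}\|u(t)-e^{it\De}u_+\|_{H^1}=0.
\end{equation}
Moreover, $|x|^su_+\in L^2$ for all $u_+\in\cA$ and $0\le s<2/\al-d/2$. The set $\cA$ contains radial functions, and for each of them \eqref{scat} holds for uncountably many non-radial solutions.
\end{thm}

In particular, the final state may be arbitrarily small in any Sobolev space. By the results recalled above, the range of $\al$ is optimal. The number $2/\al-d/2$ is the order of the scaling critical weight, so our final states have every subcritical amount of decay. We do not treat $d=1$, nor uniqueness among radial solutions.

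For the second question, let $\mu=1$ and
\[
 \frac{2-d+\sqrt{d^2+12d+4}}{2d}<\al<\frac4d,\qquad \Sigma:=\{f\in H^1\mid xf\in L^2\}.
\]
Then every solution with $u(0)\in\Sigma$ satisfies \eqref{scat} for some $u_+\in\Sigma$, and $u(0)\mapsto u_+$ is a bijection of $\Sigma$, see \cite{T1} and \cite[Chapter 7]{Ca}. Its inverse is the wave operator $\Omega_+$ studied in \cite{Le}.

\begin{cor}\label{cor}
In this case, if $d\ge3$, then $\Omega_+$ has no continuous extension $O\to L^2$ to any non-empty open subset $O$ of $H^1$ or of $L^2$.
\end{cor}

\subsection{Difficulties and ideas in the proof}
Two solutions with the same final state have a difference which grows from zero as $t$ decreases from $\I$. This calls for a potential $|u|^\al$ which is not integrable in time, although $u$ has to scatter. A self-similar solution $S$ meets both demands. It has $\|S(t)\|_\I^\al\sim1/t$, while the mass of its core $|x|\lec\sqrt t$ decays like $t^{-2\de}$. Our plan is to find an unstable self-similar solution and then to make its mass finite. This plan is due to Jia and \v Sver\'ak \cite{JS} for the Navier--Stokes equations. It was carried out with an external force by Vishik \cite{V} for the Euler equations, and by Albritton, Bru\'e and Colombo \cite{ABC} for Navier--Stokes. From the last two works we also take the device of deriving self-similar instability from a steady one in a singular limit. There is no force in our problem. For earlier work on self-similar solutions of NLS, see \cite{KW,CW2}.

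The first difficulty is to find an instability, especially in the defocusing case. We let the phase of $S$ rotate rapidly in $\log t$. Then the core approaches a standing wave whose frequency lies inside the continuous spectrum, namely an oscillating solution of the nonlinear Helmholtz equation, cf.~\cite{MMP}. We choose it to contain a large, almost flat piece of a periodic wave. Such a piece is unstable under transverse perturbations for both signs of $\mu$. This is akin to the transverse instability of solitons \cite{ZR,KT,RT}, and we prove it by a Birman--Schwinger argument.

The second difficulty is that the linear interaction with the core is large and lasts forever, so the free flow cannot serve as the reference. A similar difficulty arises in Nakanishi's work \cite{N2} on NLS with a potential. There the reference flow is the equation linearized around the non-dispersive part of the solution, and the compactness argument is run on a {\it sequence of such equations}, whose time-dependent coefficients vary along the sequence. We need only a simple compactness statement of this kind, Lemma \ref{lem:cpt}, since we work on one rescaled time interval at a time. It shows that the growing modes form a finite dimensional space, and it transfers the instability from the standing wave to $S$. Also as in \cite{N2}, our solutions are defined as weak limits along a sequence of times, and their scattering states are identified afterwards. In \cite{N2} this avoids a final state problem not known to be uniquely solvable. Here it produces the different solutions.

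The third difficulty is that $S$ has infinite mass, carried by waves of high velocity. A plain cut-off leaves too large an error in general, and $F$ is not smooth at $0$. We replace the tail of $S$ by an approximate solution of high order which does not vanish. This freedom also makes $\cA$ dense.

\subsection{Notation}
The $L^p(\R^d)$ norm is denoted by $\|\cdot\|_p$, and $\hat f$ is the unitary Fourier transform. Radial functions are identified with functions of $r=|x|$. A function is called {\it odd} if it is odd in $x_2$. The real derivative $F'(z):\C\to\C$ is continuous in $z$, and $|F'(z)|\lec|z|^\al$. For $\R$-linear operators, $L^2$ is regarded as a real Hilbert space, and spectral notions refer to its complexification. A table of symbols is given at the end.

\subsection{Known facts}\label{ss:facts}
Put $q:=4(\al+2)/(d\al)>\al+2$. The pair $(q,\al+2)$ is admissible for the Strichartz estimates. We use the following, for which we refer to \cite{Ca,T2,CS}.
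\begin{enumerate}
\item The Cauchy problem for \eqref{NLS} with $L^2$ data has a unique solution in $C(\R;L^2)\cap L^q_{\rm loc}(\R;L^{\al+2})$. For $H^1$ data it belongs to $C(\R;H^1)$, it is unique in $L^\I_{\rm loc}(\R;H^1)$, and it conserves $\|u\|_2$ and
\[
 E(u):=\frac12\|\na u\|_2^2+\frac\mu{\al+2}\|u\|_{\al+2}^{\al+2}.
\]
These two quantities bound $\|u\|_{H^1}$. By the Rellich theorem and uniqueness, weak convergence of the data in $H^1$ implies weak convergence of the solutions at each time.
\item If $f_n\weakto0$ in $L^2$, then $e^{it\De}f_n\to0$ in $L^2_{\rm loc}(\R^{1+d})$. This follows from the local smoothing estimate in $L^2_tH^{1/2}_{\rm loc}$.
\item For $f\in L^2$, $e^{it\De}f-(2it)^{-d/2}e^{i|x|^2/4t}\hat f(x/2t)\to0$ in $L^2$ as $t\to\I$.
\end{enumerate}

\section{Standing waves}
The function $e^{-it}Q(|x|)$ solves \eqref{NLS} if $Q$ is the real solution of
\begin{equation}\label{eq Q}
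 Q''+\frac{d-1}rQ'+Q=\mu F(Q),\qquad Q(0)=a,\quad Q'(0)=0.
\end{equation}
We take $0<a<a_*$, where $a_*:=1$ for $\mu=1$ and $a_*:=\I$ for $\mu=-1$. The goal of this section is to choose $a$ so that this standing wave is linearly unstable.

\subsection{Radial solutions}
\begin{lem}\label{lem:Q}
For $0<a<a_*$, the solution $Q=Q_a$ of \eqref{eq Q} is global, and $Q(r),Q'(r)\to0$ as $r\to\I$. Moreover, there are $a_j\in(0,a_*)$, $R_j\to\I$ and a non-constant periodic solution $\phi$ of
\begin{equation}\label{eq phi}
 \phi''+\phi=\mu F(\phi)
\end{equation}
such that $Q_{a_j}(|x+R_je_1|)\to\phi(x_1)$ locally uniformly on $\R^d$.
\end{lem}
\begin{proof}
The even function $V(s):=s^2-\frac{2\mu}{\al+2}|s|^{\al+2}$ is strictly increasing on $[0,a_*)$, and
\[
 \cE:=(Q')^2+V(Q)\quad\text{satisfies}\quad \cE'=-2(d-1)(Q')^2/r.
\]
Hence $|Q|\le a$, $0\le\cE\le V(a)$, the solution is global, and $\int_1^\I(Q')^2dr/r<\I$. Choose $r_n\to\I$ with $\int_{r_n}^{r_n+1}(Q')^2dr\to0$. A subsequence of $Q(r_n+\cdot)$ converges in $C^1([0,1])$ to a constant solution of \eqref{eq phi} of modulus at most $a$, which must be $0$. Since $\cE$ is monotone, $\cE\to0$ as $r\to\I$. This proves the first claim.

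For $a>1/2$, choose $R(a)$ with $\cE(R(a))=V(1/2)$. We claim that $R(a)\to\I$ as $a\to a_*$. If $\mu=1$, then $Q_a\to1$ in $C^1_{\rm loc}$, so $\cE(r)\to V(1)>V(1/2)$ for each $r$, and the claim follows. If $\mu=-1$, we use the Pohozaev identity
\[
 r^d\cE+(d-2)r^{d-1}QQ'=\int_0^r\Big[2Q^2+\frac{4-(d-2)\al}{\al+2}|Q|^{\al+2}\Big]s^{d-1}ds.
\]
For $a\ge1$, \eqref{eq Q} gives $|Q'(s)|\le2a^{\al+1}s/d$, so $Q\ge a/2$ on $[0,a^{-\al/2}]$. Thus for fixed $r>0$ and large $a$, the right side is at least $ca^{\al+2-d\al/2}$, which tends to $\I$. The left side is at most $(r^d+dr^{d-1})\cE(r)$. Hence $\cE(r)\to\I$, and the claim follows again.

At $r=R(a)$, the point $(Q,Q')$ lies on the closed orbit $\{(\phi')^2+V(\phi)=V(1/2),\ |\phi|\le1/2\}$ of \eqref{eq phi}. Take $a_j\to a_*$ along which this point converges, and put $R_j:=R(a_j)$. By continuous dependence, $Q_{a_j}(R_j+\cdot)$ converges locally uniformly to a solution $\phi$ on that orbit. Finally, $|x+R_je_1|-R_j\to x_1$ locally uniformly.
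\end{proof}

\subsection{Linear instability}
\begin{prop}\label{prop:inst}
There are $a\in(0,a_*)$, $\la>0$ and a non-zero odd function $f_0\in H^2(\R^d;\C)$ such that $w=e^{-(i+\la)t}f_0$ solves
\begin{equation}\label{lin Q}
 i\p_tw+\De w=\mu F'(e^{-it}Q_a)w.
\end{equation}
\end{prop}
\begin{proof}
For $Q=Q_a$, put
\[
 L_-:=-\De-1+\mu|Q|^\al,\qquad L_+:=-\De-1+\mu(\al+1)|Q|^\al.
\]
Writing $f_0=w_1+iw_2$ with real $w_1,w_2$, we have to solve
\begin{equation}\label{ev}
 L_+w_1=\la w_2,\qquad L_-w_2=-\la w_1.
\end{equation}
Let $L:=L_+$ if $\mu=1$, and $L:=L_-$ if $\mu=-1$. The other operator is $L-Y$, where $Y:=\al|Q|^\al$. On the real odd functions in $L^2$, define
\[
 B_\nu:=Y^{1/2}m_\nu(L)Y^{1/2},\qquad m_\nu(s):=\frac s{s^2+\nu^2}\qquad(\nu>0).
\]
This operator is self-adjoint and norm continuous in $\nu$, and it tends to $0$ as $\nu\to\I$. It is compact, because $m_\nu(L):L^2\to H^2$ is bounded and $Y$ vanishes at infinity.

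Suppose that
\begin{equation}\label{test}
 \LR{B_\nu\psi,\psi}>\|\psi\|_2^2\quad\text{for some $\nu>0$ and some real odd $\psi$.}
\end{equation}
Then the top of the spectrum of $B_\la$ equals $1$ for some $\la>\nu$, so there is $\psi_0\ne0$ with $B_\la\psi_0=\psi_0$. Put
\[
 f_1:=L(L^2+\la^2)^{-1}Y^{1/2}\psi_0,\qquad f_2:=\la(L^2+\la^2)^{-1}Y^{1/2}\psi_0.
\]
Then $Y^{1/2}f_1=\psi_0\ne0$, $Lf_2=\la f_1$ and $Lf_1+\la f_2=Yf_1$. So \eqref{ev} holds with $(w_1,w_2)=(f_2,f_1)$ if $\mu=1$, and with $(w_1,w_2)=(-f_1,f_2)$ if $\mu=-1$.

It remains to arrange \eqref{test}. Let $\phi$ be as in Lemma \ref{lem:Q}, and let $L^\phi$ be the operator $L$ with $Q$ replaced by $\phi(x_1)$. Put $\phi_*:=\phi'$ if $\mu=1$, and $\phi_*:=\phi$ if $\mu=-1$. By \eqref{eq phi} and its derivative, $L^\phi[\phi_*(x_1)]=0$. Since the zeros of $\phi$ are isolated, we can fix $\e>0$ such that the set $\{|\phi|\le2\e\}$ carries less than $1/100$ of the integral of $\phi_*^2$ over a period. Put
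\[
 \nu:=\al\e^\al/5,\qquad g_\ell(x):=\chi(x/\ell)\phi_*(x_1)\sin(\sqrt\nu x_2),
\]
with a non-zero, real and radial $\chi\in C_c^\I$. As $\ell\to\I$, we have $\|g_\ell\|_2\sim\ell^{d/2}$ and $\|(L^\phi-\nu)g_\ell\|_2\lec\ell^{d/2-1}$. Averaging over the periods, we can fix $\ell$ so large that
\[
 \|(L^\phi-\nu)g_\ell\|_2<\tfrac\nu8\|g_\ell\|_2,\qquad \|1_{|\phi(x_1)|\le2\e}\,g_\ell\|_2<\tfrac18\|g_\ell\|_2.
\]
Now let $a:=a_j$ and $g:=g_\ell(\cdot-R_je_1)/\|g_\ell\|_2$, which is odd. For large $j$, Lemma \ref{lem:Q} yields
\[
 \|(L-\nu)g\|_2<\nu/8,\qquad \|g-\tilde g\|_2<1/8,\qquad\text{where }\tilde g:=1_{|Q|\ge\e}\,g.
\]
Since $|m_\nu|\le m_\nu(\nu)=1/(2\nu)$ and $|m_\nu'|\le\nu^{-2}$, the spectral theorem gives
\[
 \LR{m_\nu(L)\tilde g,\tilde g}\ge\LR{m_\nu(L)g,g}-\frac1{8\nu}\ge\frac1{2\nu}-\frac1{8\nu}-\frac1{8\nu}=\frac1{4\nu}.
\]
The left side equals $\LR{B_\nu\psi,\psi}$ for $\psi:=Y^{-1/2}\tilde g$, while $\|\psi\|_2^2\le1/(\al\e^\al)=1/(5\nu)$. This proves \eqref{test}.
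\end{proof}

We fix these $a$, $\la$, $f_0$ and $Q=Q_a$ for the rest of the paper.

\section{Self-similar solutions}
For $0<h\le1$ and a radial function $\Psi$, put
\begin{equation}\label{def S}
 (\cS_h\Psi)(t,x):=(ht)^{-1/\al-i/h}e^{i|x|^2/8t}\Psi(|x|/\sqrt{ht})\qquad(t>0).
\end{equation}
Direct computation shows that $u=\cS_h\Psi$ satisfies
\begin{equation}\label{S conj}
 i\p_tu+\De u-\mu F(u)=(ht)^{-1}\cS_h[\cL_h\Psi-\mu F(\Psi)],
\end{equation}
where
\[
 \cL_h:=\p_r^2+\frac{d-1}r\p_r+k^2-ih\de,\qquad k(r):=\sqrt{1+h^2r^2/16}.
\]
Let $\Phi_h$ be the solution of
\begin{equation}\label{eq Phi}
 \cL_h\Phi_h=\mu F(\Phi_h),\qquad\Phi_h(0)=a,\quad\Phi_h'(0)=0.
\end{equation}
For $h=0$ this is \eqref{eq Q}. Hence $\Phi_h\to Q$ in $C^1([0,R])$ as $h\to0$, for each $R$.

\subsection{Convergence to the standing wave}
\begin{lem}\label{lem:unif}
For small $h>0$, $\Phi_h$ is global and $|\Phi_h(r)|\lec r^{-c}$ for some $c>0$. Moreover, $\|\Phi_h-Q\|_\I\to0$ as $h\to0$.
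\end{lem}
\begin{proof}
In this proof, constants are independent of $h$, and $\Phi=\Phi_h$. Put
\[
 p:=(r^{d-1}k)^{1/2},\quad \psi:=p\Phi,\quad m:=k^{-2}p^{-\al},\quad y:=\frac{hr}{4k}\in[0,1),
\]
and introduce the variable $s$ by $ds=k\,dr$. Then \eqref{eq Phi} becomes
\[
 \psi_{ss}+\psi=\Big[\frac{p_{ss}}p+\frac{ih\de}{k^2}+\mu m|\psi|^\al\Big]\psi,\qquad m|\psi|^\al=\frac{|\Phi|^\al}{k^2},
\]
and we have
\[
 \p_r\log p^2=\frac{d-1+y^2}r,\qquad\Big|\frac{p_{ss}}p\Big|\lec\frac1{(kr)^2},\qquad\frac{|p_s|}p+\frac{|m_s|}m\lec\frac1{kr}.
\]
Let $H_0:=|\psi_s|^2+|\psi|^2$ and $H:=H_0-\frac{2\mu}{\al+2}m|\psi|^{\al+2}$. Then
\[
 H_s=2\operatorname{Re}\Big[\Big(\frac{p_{ss}}p+\frac{ih\de}{k^2}\Big)\psi\overline{\psi_s}\Big]-\frac{2\mu}{\al+2}m_s|\psi|^{\al+2}.
\]
As long as $|\Phi|^\al\le\e\le1/4$ and $r\ge1$, we have $|H-H_0|\le\e H_0$. Since $h\de/k=4\de y/r$, it follows that
\[
 r\p_r(H/p^2)\le\big[4\de y-(d-1+y^2)+C\e+C/r\big]H/p^2.
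\]
Now $d-1+y^2-dy=(1-y)(d-1-y)\ge0$. Hence
\[
 4\de y-(d-1+y^2)\le-c_0(d-1+y^2)\le-c_0,\qquad c_0:=1-4\de/d>0.
\]
Fix $\e$ small and $R_0$ large so that $C\e+C/R_0\le c_0/2$. Note that $|\Phi|^2\le H_0/p^2\lec|\Phi|^2+|\Phi'|^2$. A continuity argument now yields $\e_0>0$ with the following property. If $R\ge R_0$ and $|\Phi(R)|+|\Phi'(R)|\le\e_0$, then $\Phi$ is global and
\[
 |\Phi(r)|\lec\big(|\Phi(R)|+|\Phi'(R)|\big)(R/r)^{c_0/4}\qquad(r\ge R).
\]
Since $\Phi_h\to Q$ in $C^1([0,R])$ and $|Q(R)|+|Q'(R)|\to0$ as $R\to\I$, all the claims follow.
\end{proof}

\subsection{Behavior at spatial infinity}
In this subsection $h>0$ is fixed. In the variable $r^2$, the equation $\cL_h\Psi=0$ has an irregular singularity of rank one at infinity. By the classical theory \cite[Chapter 7]{Ol}, it has two solutions satisfying, as $r\to\I$,
\begin{equation}\label{Phi pm}
\begin{split}
 &\Phi_\pm=e^{\pm ihr^2/8}r^{-d/2\pm(2\de+2i/h)}(1+O(r^{-2})),\\
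 &\Phi_\pm'=\pm\frac{ihr}4\Phi_\pm\cdot(1+O(r^{-2})).
\end{split}
\end{equation}
In particular $|\Phi_+|\sim r^{-\ga}$. We write $[\Psi]:=|\Psi|+|\Psi'|/r$.

\begin{lem}\label{lem:ODE}
Let $\cL_h\Psi=g$ for large $r$, and let $c>0$.
\begin{enumerate}
\item If $|g|\lec r^{-c}|\Psi|$, then $[\Psi-b\Phi_+]=o(r^{-\ga})$ for some $b\in\C$.
\item If $|g|\lec r^{-c}|\Psi|+r^{-d/2-2\de-c}$ and $[\Psi]=o(r^{-\ga})$, then $[\Psi]\lec r^{-d/2-2\de}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $(\Psi,\Psi')=b_+(\Phi_+,\Phi_+')+b_-(\Phi_-,\Phi_-')$. The Wronskian of $\Phi_\pm$ is a non-zero multiple of $r^{1-d}$, so
\[
 [\Psi]\sim r^{-\ga}(|b_+|+r^{-4\de}|b_-|),\qquad|b_\pm'|\lec r^{d/2-1\mp2\de}|g|.
\]
In case (1), $N:=|b_+|+r^{-4\de}|b_-|$ satisfies $|b_+'|+r^{-4\de}|b_-'|\lec r^{-1-c}N$. By Gronwall's inequality, $N$ is bounded. Hence $b_+$ converges and $b_-=o(r^{4\de})$.

In case (2), we have $b_+\to0$. Suppose that $[\Psi]\lec r^{-d/2+\nu}$ for some $\nu\in[-2\de,2\de]$, which is true for $\nu=2\de$. Then $|g|\lec r^{-d/2+\nu-c}$. Integrating $b_+'$ from infinity and $b_-'$ from a fixed radius, we obtain
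\[
 |b_+|\lec r^{\nu-2\de-c},\qquad|b_-|\lec1+r^{\nu+2\de-c/2}.
\]
So $\nu$ can be replaced by $\max(\nu-c/2,-2\de)$. Finitely many steps lead to $\nu=-2\de$.
\end{proof}

\begin{prop}\label{prop:far}
For small $h>0$, there is $b\ne0$ such that $[\Phi_h-b\Phi_+]=o(r^{-\ga})$.
\end{prop}
\begin{proof}
The existence of $b$ follows from Lemmas \ref{lem:unif} and \ref{lem:ODE}(1). If $b=0$, then Lemma \ref{lem:ODE}(2) gives $r^{d-1}|\Phi_h\Phi_h'|\lec r^{-4\de}\to0$. This contradicts the identity
\[
 r^{d-1}\operatorname{Im}(\overline{\Phi_h}\Phi_h')=h\de\int_0^r|\Phi_h(s)|^2s^{d-1}ds,
\]
which follows from \eqref{eq Phi}.
\end{proof}

By \eqref{S conj}, $S_h:=\cS_h\Phi_h$ is a solution of \eqref{NLS} for $t>0$.

\section{Linearized equations}
\subsection{Compactness for a sequence of equations}
Let $A(t,x)$ be a bounded function on $[0,1]\times\R^d$ with values in the $\R$-linear maps of $\C$. For $f\in L^2$, we solve
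\[
 i\p_tw+\De w=Aw,\qquad w(1)=f,
\]
and put $U[A]f:=w(0)$ and $K[A]:=U[A]-e^{-i\De}$. The next lemma is the counterpart of \cite[Lemma 5.1]{N2} in our setting.

\begin{lem}\label{lem:cpt}
Suppose that $A_n\to A$ in $L^\I$, that $\sup_t|A(t,x)|\to0$ as $|x|\to\I$, and that $f_n\weakto f$ in $L^2$. Then $K[A_n]f_n\to K[A]f$ strongly in $L^2$. In particular, $K[A]$ is compact.
\end{lem}
\begin{proof}
Let $w_n$ and $w$ be the corresponding solutions. Put $l_n:=e^{i(t-1)\De}(f_n-f)$ and $z_n:=w_n-w-l_n$. Then
\[
 i\p_tz_n+\De z_n=A_nz_n+A_nl_n+(A_n-A)w,\qquad z_n(1)=0.
\]
The last two terms tend to $0$ in $L^1([0,1];L^2)$, by Section \ref{ss:facts}(2) and the decay of $A$. Gronwall's inequality gives $z_n(0)=K[A_n]f_n-K[A]f\to0$.
\end{proof}

\subsection{The return map}
For small $h>0$ and $0\le t\le1$, put $\La:=1+h$ and
\begin{equation}\label{def T}
\begin{split}
 &A_h(t):=\mu F'(S_h(1/h+t)),\qquad D_hf(x):=\La^{-1/\al-i/h}f(\La^{-1/2}x),\\
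 &T_h:=U[A_h]D_h.
\end{split}
\end{equation}
For $h=0$, put $A_0(t):=\mu F'(e^{-it}Q)$, $D_0:=e^{-i}$ and $T_0:=U[A_0]D_0$. The map $T_h$ is one step of the linearized flow backward in time, in self-similar variables. Note that $\|D_hf\|_2=\La^{-\de}\|f\|_2$. Since $A_h$ is radial, $T_h$ preserves the odd functions.

\begin{prop}\label{prop:T}
For small $h>0$, the spectrum of $T_h$ in $\{|z|>\La^{-\de}\}$ consists of isolated eigenvalues of finite algebraic multiplicity. One of them, $z_1$, satisfies $|z_1|>1$ and has an odd eigenvector.
\end{prop}
\begin{proof}
Write $T_h=V_h+K_h$ with $V_h:=e^{-i\De}D_h$ and $K_h:=K[A_h]D_h$. Then $\|V_h\|=\La^{-\de}$, and $K_h$ is compact by Lemmas \ref{lem:unif} and \ref{lem:cpt}. The analytic Fredholm theorem gives the first claim, also for $h=0$.

As $h\to0$, both $D_h$ and its adjoint converge strongly to those at $h=0$. By \eqref{def S} and Lemma \ref{lem:unif}, $S_h(1/h+t)\to e^{-it}Q$ uniformly on $[0,1]\times\R^d$, so $A_h\to A_0$ in $L^\I$. Hence, if $h_n\to0$ and $f_n\weakto f$, then Lemma \ref{lem:cpt} shows that both $K_{h_n}f_n$ and $K_0f_n$ converge strongly to $K_0f$. Therefore $\|K_h-K_0\|\to0$.

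Now restrict all the operators to the odd functions. Proposition \ref{prop:inst} says that $T_0f_0=e^\la f_0$. Take a circle $\Gamma$ centered at $e^\la$, which bounds a closed disc in $\{|z|>1\}$ and does not meet the spectrum of $T_0$. By the Neumann series, $R_h(z):=(z-V_h)^{-1}$ is uniformly bounded and converges strongly to $R_0(z)$, uniformly on $\Gamma$. Since $K_0$ is compact, $R_h(z)K_h\to R_0(z)K_0$ in norm, uniformly on $\Gamma$. Thus for small $h$ the resolvent
\[
 (z-T_h)^{-1}=(1-R_h(z)K_h)^{-1}R_h(z)
\]
exists on $\Gamma$, and it converges strongly and uniformly to $(z-T_0)^{-1}$. Consequently
\[
 \frac1{2\pi i}\oint_\Gamma(z-T_h)^{-1}f_0\,dz\to f_0\ne0,
\]
so $T_h$ has spectrum inside $\Gamma$ for small $h$.
\end{proof}

From now on we fix $h>0$ so small that Propositions \ref{prop:far} and \ref{prop:T} hold, and we drop it from $\Phi$, $S$, $A$, $D$ and $T$. Implicit constants may depend on $h$.

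\section{Approximate solutions of finite mass}
Define $(\cM v)(t,x):=t^{-d/2}e^{i|x|^2/4t}v(t,x/t)$, which preserves the $L^2$ norm at each $t$. For $u=\cM v$, with $v=v(t,\xi)$, we have
\begin{equation}\label{def R}
\begin{split}
 &i\p_tu+\De u-\mu F(u)=\cM\cR(v),\\
 &\cR(v):=i\p_tv+t^{-2}\De v-\mu t^{-1-\ka}F(v).
\end{split}
\end{equation}
Self-similar functions are transformed as follows:
\begin{equation}\label{def G}
\begin{split}
 &\cS_h\Psi=\cM\big[t^{\ga/2-i/h}G(|\xi|\sqrt t)\big],\\
 &G(\rho):=h^{-1/\al-i/h}e^{-i\rho^2/8}\Psi(\rho/\sqrt h).
\end{split}
\end{equation}
Let $G$ be the function associated with $\Psi=\Phi$, and write $S=\cM v_S$. By Proposition \ref{prop:far} and \eqref{Phi pm}, there is $b_*\ne0$ such that, as $\rho\to\I$,
\[
 G(\rho)=G_0(\rho)+o(\rho^{-\ga}),\qquad G'(\rho)=o(\rho^{1-\ga}),\qquad G_0(\rho):=b_*\rho^{-\ga+2i/h}.
\]
Near $\rho=0$, $G$ is bounded and $G'=O(\rho)$. Hence, with $\fy_*(\xi):=G_0(|\xi|)$,
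\begin{equation}\label{vS}
\begin{split}
 &|v_S|\lec|\xi|^{-\ga},\qquad t^{-1}|\na v_S|\lec|\xi|^{1-\ga},\\
 &v_S(t,\xi)\to\fy_*(\xi),\qquad t^{-1}\na v_S(t,\xi)\to0\qquad(t\to\I,\ \xi\ne0).
\end{split}
\end{equation}

We define $\cA$ to be the set of all $u_+$ for which
\begin{equation}\label{def A}
 \fy(\xi):=(2i)^{-d/2}\hat u_+(\xi/2)
\end{equation}
is smooth and nowhere zero on $\R^d\setminus\{0\}$, equals $\fy_*$ near $0$, and equals $e^{-|\xi|}$ for large $|\xi|$. The properties of $\cA$ stated in Theorem \ref{main} are checked in Appendix \ref{app}.

\begin{prop}\label{prop:app}
For each $u_+\in\cA$, there are $t_*>0$ and $u_a\in C([t_*,\I);H^2)\cap C^1([t_*,\I);L^2)$, radial if $u_+$ is radial, such that $e:=i\p_tu_a+\De u_a-\mu F(u_a)$ satisfies
\begin{equation}\label{app1}
 \|e(t)\|_2\lec t^{-1-2\de},\qquad\|u_a(t)-S(t)\|_\I\lec t^{-d/2},
\end{equation}
and, as $t\to\I$,
\begin{equation}\label{app2}
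\begin{split}
 &\|u_a(t)-e^{it\De}u_+\|_2+\|u_a(t)\|_{\al+2}\to0,\\
 &\|\na u_a(t)\|_2\to\|\na u_+\|_2.
\end{split}
\end{equation}
\end{prop}
\begin{proof}
Fix $c>0$ such that $\fy=\fy_*$ for $|\xi|<4c$.

{\it Step 1: the exterior solution.} On $\{|\xi|>c\}$, define $v^0:=\fy$ and
\begin{equation}\label{iter}
 v^{m+1}(t):=\fy+i\int_t^\I\big[\mu s^{-1-\ka}F(v^m(s))-s^{-2}\De v^m(s)\big]ds.
\end{equation}
In this region $\fy$ is bounded, and each of its derivatives is $O(|\fy|)$. Write $v^m=\fy z^m$. Then the integrand, divided by $\fy$, is
\[
 \mu s^{-1-\ka}|\fy|^\al F(z^m)-s^{-2}\fy^{-1}\De(\fy z^m).
\]
Here $|\fy|^\al$ and the coefficients of $\fy^{-1}\De\fy$, regarded as a differential operator, are bounded with all their derivatives. Also $F$ is smooth near $1$, and $\ka<1$. By induction on $m$, for $t$ large depending on $m$,
\[
 z^m-1=O(t^{-\ka}),\qquad z^{m+1}-z^m=O(t^{-(m+1)\ka}),
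\]
uniformly in $\xi$, together with each $\xi$-derivative. For $m\ge1$ it follows that
\begin{equation}\label{res}
\begin{split}
 \cR(v^m)&=t^{-2}\De(v^m-v^{m-1})-\mu t^{-1-\ka}[F(v^m)-F(v^{m-1})]\\
 &=O(t^{-1-(m+1)\ka}|\fy|).
\end{split}
\end{equation}
Fix $m\ge1$ with $(m+1)\ka>2\de$.

{\it Step 2: matching.} Step 1 applies equally to $\fy_*$, on $\{|\xi|>c'\}$ for any $c'>0$. Call the iterate $v_*^m$. Since \eqref{iter} is local in $\xi$, we have $v^m=v_*^m$ for $c<|\xi|<4c$. The iteration commutes with rotations and with the scaling $v\mapsto l^{\ga-2i/h}v(l^{-2}t,l\xi)$, which leave $\fy_*$ invariant. Hence
\[
 v_*^m=t^{\ga/2-i/h}G_m(|\xi|\sqrt t)
\]
for some function $G_m$ defined for large $\rho$. Let $\Phi^m$ correspond to $G_m$ by \eqref{def G}. The bounds of Step 1 at $|\xi|=1$ give $G_m-G_0=O(\rho^{-\ga-2\ka})$ and $G_m'=O(\rho^{-\ga-1})$. With \eqref{S conj} and \eqref{res}, we obtain
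\[
 [\Phi^m-\Phi]=o(r^{-\ga}),\qquad\cL_h\Phi^m-\mu F(\Phi^m)=O(r^{-\ga-2(m+1)\ka}).
\]
We have $|F(\Phi)-F(\Phi^m)|\lec r^{-2\ka}|\Phi-\Phi^m|$ and $\ga+2(m+1)\ka>d/2+2\de$. So Lemma \ref{lem:ODE}(2) yields $[\Phi-\Phi^m]\lec r^{-d/2-2\de}$. By \eqref{def G}, this implies
\begin{equation}\label{match}
 |v_S-v^m|+t^{-1}|\na(v_S-v^m)|\lec t^{-2\de}\qquad(2c\le|\xi|\le3c).
\end{equation}

{\it Step 3: gluing.} Take a smooth radial $\chi:\R^d\to[0,1]$ equal to $1$ for $|\xi|\le2c$ and to $0$ for $|\xi|\ge3c$. Put $v_a:=\chi v_S+(1-\chi)v^m$ and $u_a:=\cM v_a$. Since $\cR(v_S)=0$,
\[
\begin{split}
 \cR(v_a)={}&(1-\chi)\cR(v^m)+t^{-2}(2\na\chi\cdot\na+\De\chi)(v_S-v^m)\\
 &+\mu t^{-1-\ka}\big[\chi F(v_S)+(1-\chi)F(v^m)-F(v_a)\big].
\end{split}
\]
By \eqref{res} and \eqref{match}, each term is $O(t^{-1-2\de})$ in $L^2$. Moreover, $v_a-v_S$ is bounded, by \eqref{vS}. This proves \eqref{app1}.

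Since $\ga<d/2$, \eqref{vS}, Step 1 and dominated convergence give
\[
 (1+|\xi|)(v_a-\fy)\to0,\qquad t^{-1}\na v_a\to0\qquad\text{in }L^2.
\]
Together with Section \ref{ss:facts}(3), $\na u_a=\cM(\frac i2\xi v_a+t^{-1}\na v_a)$ and $\|u_a\|_\I\lec t^{-1/\al}$, this proves \eqref{app2}.
\end{proof}

\section{Nonlinear perturbation estimates}
Fix $u_+\in\cA$ and $u_a$ as above. Put $t_n:=\La^n/h$, so that $t_{n+1}-t_n=\La^n$. We rescale $[t_n,t_{n+1}]$ to $[0,1]$ by
\begin{equation}\label{window}
 u^{[n]}(t,x):=\La^{n(1/\al+i/h)}u(t_n+\La^nt,\La^{n/2}x).
\end{equation}
This is a symmetry of \eqref{NLS}, and
\begin{equation}\label{window2}
\begin{split}
 &S^{[n]}=S^{[0]},\qquad u^{[n]}(1)=Du^{[n+1]}(0),\\
 &\|u^{[n]}(t)\|_2=\La^{n\de}\|u(t_n+\La^nt)\|_2.
\end{split}
\end{equation}
The error of $u_a^{[n]}$ in the equation is $e_n:=\La^ne^{[n]}$. By \eqref{app1}, uniformly on $[0,1]$,
\begin{equation}\label{en}
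 \|e_n\|_2\lec\La^{-n\de},\qquad\|u_a^{[n]}-S^{[0]}\|_\I\lec\La^{-n\ga/2}.
\end{equation}
The function $u_a^{[n]}+w$ solves \eqref{NLS} on $[0,1]$ if and only if
\begin{equation}\label{eq w}
\begin{split}
 &i\p_tw+\De w-Aw=N_n(w)-e_n,\\
 &N_n(w):=\mu[F(u_a^{[n]}+w)-F(u_a^{[n]})]-Aw.
\end{split}
\end{equation}
On the interval $[0,1]$, let $X:=C_tL^2\cap L^q_tL^{\al+2}$ and $X^*:=L^1_tL^2+L^{q'}_tL^{(\al+2)'}$.

\begin{lem}\label{lem:step}
For any $\e>0$, there are $\eta>0$ and $n_1$ with the following property. For $n\ge n_1$ and $\|f\|_2\le\eta$, \eqref{eq w} has a solution with $w(1)=Df$ and
\begin{equation}\label{w bd}
 \|w\|_X\le C(\|f\|_2+\La^{-n\de}),
\end{equation}
where $C$ is independent of $\e$. Writing $w(0)=Tf+\Theta_n(f)$, we have, for $\|f\|_2,\|\tilde f\|_2\le\eta$,
\begin{equation}\label{Theta}
 \|\Theta_n(0)\|_2\le C\La^{-n\de},\qquad\|\Theta_n(f)-\Theta_n(\tilde f)\|_2\le\e\|f-\tilde f\|_2.
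\end{equation}
\end{lem}
\begin{proof}
Since $A$ is bounded, the Strichartz estimates on short subintervals give
\begin{equation}\label{Stz}
 \|w\|_X\lec\|w(1)\|_2+\|i\p_tw+\De w-Aw\|_{X^*}.
\end{equation}
Let $\e'>0$. The derivative $F'$ is uniformly continuous on bounded sets, $|F'(z)|\lec|z|^\al$, and $S^{[0]}$ is bounded. By \eqref{en}, for large $n$ and all $z\in\C$,
\[
 |F'(u_a^{[n]}+z)-F'(S^{[0]})|\le\e'+C_{\e'}|z|^\al.
\]
As $A=\mu F'(S^{[0]})$ and $q>\al+2$, the mean value formula and H\"older's inequality yield
\[
 \|N_n(w)-N_n(\tilde w)\|_{X^*}\le\big[\e'+C_{\e'}(\|w\|_X^\al+\|\tilde w\|_X^\al)\big]\|w-\tilde w\|_X.
\]
Also $N_n(0)=0$. Choose first $\e'$ small, and then $\eta$ small and $n_1$ large. The contraction principle, with \eqref{Stz} and \eqref{en}, gives $w$ satisfying \eqref{w bd}, and $\|w-\tilde w\|_X\lec\|f-\tilde f\|_2$. Finally, $\Theta_n(f)$ is the value at $t=0$ of the solution of the linear equation with source $N_n(w)-e_n$ and zero data at $t=1$. So \eqref{Theta} follows from \eqref{Stz}.
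\end{proof}

\section{Solutions with the same final state}
We now prove Theorem \ref{main}. By Proposition \ref{prop:T}, we can fix $\sigma$ such that
\[
 1<\sigma<\min(|z_1|,\La^\de)
\]
and the circle $|z|=\sigma$ does not meet the spectrum of $T$. Let $P$ be the Riesz projection for the spectrum in $|z|>\sigma$. It is a real operator of finite rank. Put $P':=1-P$ and $Z:=PL^2$. Then $Z$ contains a non-zero odd function, $T$ is invertible on $Z$, and for some $\theta\in(0,1)$,
\begin{equation}\label{dich}
 \|T^jP'\|\lec(\theta\sigma)^j,\qquad\|T^{-j}P\|\lec(\theta/\sigma)^j\qquad(j\ge0).
\end{equation}
Since $H^1$ is dense in $L^2$, we have $PH^1=Z$. Fix an $\R$-linear map $J:Z\to H^1$ with $PJ=1$.

\subsection{Solutions on bounded intervals}
For $\zeta\in Z$ and integers $n_0<N$, we look for $f_{n_0},\dots,f_N\in L^2$ such that
\begin{equation}\label{BVP}
\begin{split}
 &f_n=Tf_{n+1}+\Theta_n(f_{n+1})\qquad(n_0\le n<N),\\
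 &Pf_{n_0}=\zeta,\qquad f_N=JPf_N.
\end{split}
\end{equation}
We use the Lyapunov--Perron method. If $\Theta_n(f_{n+1})$ is replaced by a given $g_n$, the solution is
\[
\begin{split}
 Pf_n&=T^{n_0-n}\zeta-\sum_{n_0\le j<n}T^{j-n}Pg_j,\\
 P'f_n&=T^{N-n}P'JPf_N+\sum_{n\le j<N}T^{j-n}P'g_j,
\end{split}
\]
where $Pf_N$ in the second line is given by the first. Put $\tn{f}:=\max_n\sigma^{n-n_0}\|f_n\|_2$. By \eqref{dich},
\[
 \tn{f}\le C_*(\|\zeta\|_2+\tn{g}),
\]
with $C_*$ independent of $n_0$ and $N$. Apply Lemma \ref{lem:step} with $\e:=1/(2C_*)$. Since $1<\sigma<\La^\de$, the map $f\mapsto g:=(\Theta_n(f_{n+1}))_n$ is $\e$-Lipschitz on $\{\tn{f}\le\eta\}$ for $n_0\ge n_1$, and its value at $0$ has norm at most $C\La^{-n_0\de}$. Fix $n_0\ge n_1$ so large that $C_*C\La^{-n_0\de}\le\eta/4$ and $t_{n_0}\ge t_*$. Then for every $N>n_0$ and every
\begin{equation}\label{ball}
 \zeta\in Z,\qquad\|\zeta\|_2\le\eta/(4C_*),
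\end{equation}
the contraction principle gives a solution of \eqref{BVP} with $\tn{f}\le\eta$.

Let $w_n$ be the solution in Lemma \ref{lem:step} with $w_n(1)=Df_{n+1}$, so that $w_n(0)=f_n$. Define $u_N$ on $[t_{n_0},t_N]$ by $u_N^{[n]}:=u_a^{[n]}+w_n$. By \eqref{window2}, the pieces agree at each $t_n$, so $u_N$ is a solution of \eqref{NLS} in the class of Section \ref{ss:facts}(1). By \eqref{w bd} and \eqref{window2},
\begin{equation}\label{uN}
\begin{split}
 &\|u_N(t)-u_a(t)\|_2\le Ct^{-\de}\qquad(t_{n_0}\le t\le t_N),\\
 &P\big[(u_N-u_a)^{[n_0]}(0)\big]=\zeta,
\end{split}
\end{equation}
with $C$ independent of $N$.

\subsection{The weak limit and its scattering state}
The terminal values $f_N\in JZ$ are bounded in $H^1$, because $\dim Z<\I$. Undoing the scaling, we get
\[
 \|u_N(t_N)-u_a(t_N)\|_{H^1}\lec\La^{-N\de}\to0.
\]
So $u_N$ extends to a global solution in $H^1$, and \eqref{app2} implies
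\begin{equation}\label{EN}
 \|u_N\|_2\to\|u_+\|_2,\qquad E(u_N)\to\tfrac12\|\na u_+\|_2^2\qquad(N\to\I).
\end{equation}
In particular, $u_N$ is bounded in $L^\I(\R;H^1)$. Along a subsequence, $u_N(t)\weakto u_\zeta(t)$ in $H^1$ for every $t$, where $u_\zeta\in C(\R;H^1)$ is a solution of \eqref{NLS}. Both relations in \eqref{uN} pass to the weak limit:
\begin{equation}\label{uz}
\begin{split}
 &\|u_\zeta(t)-u_a(t)\|_2\le Ct^{-\de}\qquad(t\ge t_{n_0}),\\
 &P\big[(u_\zeta-u_a)^{[n_0]}(0)\big]=\zeta.
\end{split}
\end{equation}
The first one and \eqref{app2} show that $e^{-it\De}u_\zeta(t)\to u_+$ in $L^2$.

To get the convergence in $H^1$, we interpolate \eqref{uN} with the $H^1$ bounds. This gives, for some $c>0$,
\[
 \limsup_{N\to\I}\|u_N(t)\|_{\al+2}\le\|u_a(t)\|_{\al+2}+Ct^{-c}\to0\qquad(t\to\I).
\]
Then \eqref{EN} and the weak lower semicontinuity of the norm imply
\[
 \limsup_{t\to\I}\|\na u_\zeta(t)\|_2\le\|\na u_+\|_2.
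\]
Hence $e^{-it\De}u_\zeta(t)\to u_+$ strongly in $H^1$, which is \eqref{scat}.

By the second relation in \eqref{uz}, different $\zeta$ in the ball \eqref{ball} give different solutions. There are uncountably many such $\zeta$, since $Z\ne\{0\}$. If $u_+$ is radial, then so is $u_a$. The projection $P$ commutes with the reflection in $x_2$. Hence $u_\zeta$ cannot be radial when $\zeta$ is odd and non-zero. Together with Appendix \ref{app}, this completes the proof of Theorem \ref{main}.\qed

\subsection{Discontinuity of the wave operator}
We prove Corollary \ref{cor}. Let $u_+\in\cA\cap O$, and let $u$ be any solution satisfying \eqref{scat}. Take solutions $u_n$ with $\Sigma\ni u_n(0)\to u(0)$ in $H^1$, and let $\psi_n\in\Sigma$ be their final states, so that $\Omega_+\psi_n=u_n(0)$. We claim that $\psi_n\to u_+$ in $H^1$.

Put $\beta:=\min(\al,1)$. The $H^1$ bound on $u_n$ gives a bound on $F(u_n)$ in $L^\I_tL^{2/(1+\beta)}$. By Duhamel's formula and the dispersive estimate, for any Schwartz function $g$,
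\[
 |\LR{\psi_n-e^{-it\De}u_n(t),g}|\le C_g\int_t^\I s^{-d\beta/2}ds.
\]
The integral is finite, since $d\ge3$ and $\al>2/d$. Letting $n\to\I$ and then $t\to\I$, we obtain $\psi_n\to u_+$ as distributions. Moreover, the conservation laws give
\[
 \|\psi_n\|_{H^1}^2=\|u_n\|_2^2+2E(u_n)\to\|u\|_2^2+2E(u)=\|u_+\|_{H^1}^2.
\]
This proves the claim. A continuous extension of $\Omega_+$ to $O$ would therefore take the value $u(0)$ at $u_+$, for every solution $u$ of \eqref{scat}. This contradicts Theorem \ref{main}.\qed

\appendix
\section{Density of the final states}\label{app}
There is a radial $\fy_0$ with the properties listed after \eqref{def A}, obtained by joining $\log\fy_*$ smoothly to $-|\xi|$ and exponentiating. For any complex $g\in C_c^\I(\R^d\setminus\{0\})$, the function $\fy_0e^g$ has those properties too. Since $\ga<d/2$, the measure $d\nu:=(1+|\xi|^2)^s|\fy_0|^2d\xi$ is finite for every $s\ge0$. Simple functions with non-zero values are dense in $L^2(\nu)$. Each of them has the form $e^g$ with $g$ bounded and measurable, and $g$ is the almost everywhere limit of a bounded sequence in $C_c^\I(\R^d\setminus\{0\})$. Hence $\cA$ is a dense subset of $H^s$.

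For $u_+\in\cA$, the smooth dyadic piece of $\fy$ at $|\xi|\sim2^{-j}$ has $H^s$ norm $O(2^{j(s+\ga-d/2)})$ as $j\to\I$. This is summable for $0\le s<d/2-\ga=2/\al-d/2$, and the part of $\fy$ away from the origin is a Schwartz function. Hence $|x|^su_+\in L^2$ for those $s$.

\section{Table of Notation}
{\small
\begin{longtable}{l|l|l}
\hline
symbols & description & defined in\\
\hline
$\al,\mu,F$ & power, sign and nonlinearity & \eqref{NLS}\\
$\de,\ga,\ka$ & scaling exponents & \eqref{exponents}\\
$Q$, $\phi$ & radial standing wave, periodic wave & \eqref{eq Q}, \eqref{eq phi}\\
$\la$, $f_0$ & unstable mode of $Q$ & Proposition \ref{prop:inst}\\
$\cS_h$, $\cL_h$, $\Phi$, $S$ & self-similar ansatz, profile, solution & \eqref{def S}--\eqref{eq Phi}\\
$\Phi_\pm$, $[\,\cdot\,]$ & linear solutions, size at infinity & \eqref{Phi pm}\\
$\La,A,D,T$ & time ratio, potential, dilation, return map & \eqref{def T}\\
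$\cM$, $\cR$ & passage to the velocity variable, residual & \eqref{def R}\\
$\cA$, $\fy$ & final states and their profiles & \eqref{def A}\\
$u_a$, $e$ & approximate solution and its error & Proposition \ref{prop:app}\\
$t_n$, $u^{[n]}$ & time steps, rescaled solution & \eqref{window}\\
$\Theta_n$ & nonlinear part of one step & Lemma \ref{lem:step}\\
$\sigma,P,Z,J$ & splitting of $T$ & \eqref{dich}\\
\hline
\end{longtable}}

\end{document}
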